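\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\a{\alpha}
\def\s{\sigma}
\def\e{\varepsilon}
\def\D{\Delta}
\def\la{\lambda}
\def\intr{\int_{\R^3}}

\begin{document}

\title[Symmetry for a static Schr\"odinger-Poisson-Slater problem]
{The sharp Lions inequality and symmetry of ground states for a
static Schr\"odinger-Poisson-Slater problem}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the symmetry of ground states of
$$ -\Delta u+\Big(u^2\star\frac{1}{4\pi|x|}\Big)u=\mu|u|^{p-1}u
\quad\mbox{in }\R^3 .$$
In the critical case $p=2$ we prove that the radial ground state
minimizes the energy among all functions, and that it is unique and
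nondegenerate up to the invariances of the problem. This identifies
the best constant and all the optimizers in the Coulomb-Sobolev
inequality of P.-L. Lions. We deduce that ground states are radial and
unique for $p>2$ close to $2$. The proof uses a calibration built
from an auxiliary Newtonian potential.
\end{abstract}

\maketitle

\section{Introduction}

The Schr\"odinger-Poisson-Slater equation
\begin{equation}\label{eqomega}
-\D u+\omega u+\phi_u u=\mu|u|^{p-1}u\quad\mbox{in }\R^3,\qquad
\phi_u=u^2\star\frac{1}{4\pi|x|},
\end{equation}
is a simplified form of the Hartree-Fock model, in which a local
attraction competes with the Coulomb repulsion. Its static version
\begin{equation}\label{eq}
-\D u+\phi_u u=\mu|u|^{p-1}u
\end{equation}
was studied by Ruiz \cite{ruiz10} and by Ianni and Ruiz \cite{IR}. The
natural setting is the space
$$E=\{u\in D^{1,2}(\R^3):\ D(u)<+\infty\},\qquad D(u)=\intr\phi_u u^2,$$
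whose radial subspace is denoted by $E_r$. Solutions are critical
points of
$$I_\mu(u)=J(u)-\frac{\mu}{p+1}\intr|u|^{p+1},\qquad
J(u)=\frac12\intr|\nabla u|^2+\frac14D(u).$$
The theory rests on the inequality of Lions \cite{lions},
\begin{equation}\label{lions}
\intr|u|^3\le K\,\|\nabla u\|_{L^2}\,D(u)^{1/2},\qquad u\in E,
\end{equation}
which holds with $K=1$ by an integration by parts.

For $p\in(2,5)$, ground states of \eqref{eq} (nontrivial solutions of
least energy) were found in \cite{IR}. For $p=2$ the equation is
invariant under $u\mapsto u_\la=\la^2u(\la\,\cdot)$, and $\mu$ becomes
an eigenvalue. In that case it is shown in \cite{IR} that
\begin{equation}\label{mu1}
\mu_1=3\inf\Big\{J(u):\ u\in E_r,\ \intr|u|^3=1\Big\}
\end{equation}
is achieved by a positive solution of \eqref{eq} with $\mu=\mu_1$. We
fix one such solution, rescale it so that its value at the origin is
$1$, and call it $U$.

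Two questions were left open in \cite{IR}: whether ground states are
radial, and whether for $p=2$ there is a minimizer in the whole space
$E$. Optimizers of Coulomb-Sobolev inequalities were later obtained
away from the endpoints in \cite{BFV,MMV,BGMMV}. Their symmetry is
listed as an open problem in \cite{MMV,BGMMV}, and their uniqueness in
\cite{MMV}. The difficulty is that symmetrization increases the Coulomb
energy, and that the system for $(u,\phi_u)$ is not cooperative, so that
moving planes do not apply. The symmetry results in the literature
that we know of, such as \cite{GPV,WS}, treat the Coulomb term as a
small perturbation. Moreover, symmetry does break for $p<2$ in large
balls \cite{ruiz10}, and for this reason it is suggested in
\cite{BGMMV} that it might also break near the endpoint \eqref{lions}.

Our main result shows that it does not.

\begin{theorem}\label{teo1}
The best constant in \eqref{lions} is $K=3/(\sqrt2\,\mu_1)$. Equality
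holds if and only if
$$u(x)=a\,U(\la(x-x_0)),\qquad a\in\R,\ \la>0,\ x_0\in\R^3.$$
The function $U$ is radially decreasing, and $\frac{27}{4}\le\mu_1^2\le\frac{54}{7}$,
that is, $\frac7{12}\le K^2\le\frac23$.
\end{theorem}

There is no small parameter here: every solution with $p=2$ satisfies
$D(u)=2\|\nabla u\|_{L^2}^2$. Observe also that a sum of distant copies
of $U$, at arbitrary scales, gives almost equality in \eqref{lions}.

The method also gives nondegeneracy. Let $\Phi=\phi_U$ and
$$Lv=-\D v+\Phi v+2U\Big((Uv)\star\frac1{4\pi|x|}\Big)-2\mu_1Uv.$$

\begin{theorem}\label{teo2}
The kernel of $L$ in $H^1(\R^3)$ is spanned by $2U+x\cdot\nabla U$ and
$\partial_1U,\partial_2U,\partial_3U$.
\end{theorem}

With these two results we answer the symmetry question of \cite{IR}
in the range where symmetry breaking was suspected.

\begin{theorem}\label{teo3}
There exists $p_0>2$ such that for $p\in(2,p_0)$ and $\mu>0$ the ground
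state of \eqref{eq} is unique up to sign and translations, and is
radially symmetric.
\end{theorem}

The value $p_0$ comes from a compactness argument and is not explicit.
We do not settle the question for $p\in[p_0,5)$.

Theorem \ref{teo1} also gives the exact existence threshold for $p=2$.
Nonexistence was known for $\mu<2$ if $\omega=0$ \cite{IR}, and for
$\mu\le2$ if $\omega>0$ \cite{ruiz06}.

\begin{corollary}\label{cor}
Let $p=2$.
\begin{enumerate}
\item For $\mu<\mu_1$, equation \eqref{eq} has no nontrivial solution in
$E$. For $\mu=\mu_1$ its nontrivial solutions are exactly the functions
$\pm U_\la(\cdot-x_0)$.
\item For $\omega>0$, equation \eqref{eqomega} has a nontrivial solution in
$H^1(\R^3)$ if and only if $\mu>\mu_1$. In that case it has a positive
radial one.
\end{enumerate}
\end{corollary}

Let us describe the proof of Theorem \ref{teo1}. For every
$\psi\in D^{1,2}(\R^3)$ one has $D(u)\ge\int(2\psi u^2-|\nabla\psi|^2)$,
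and the problem is to choose $\psi$. Given $u\geq0$, we solve an auxiliary
equation $-\D N=\mathcal S(u,|\nabla N|)$ and take $\psi=\Psi(u,|\nabla N|)$.
The functions $\mathcal S$ and $\Psi$ are read off from the family
$U_\la$. The Bochner formula then shows that the resulting Lagrangian plus
$\D|\nabla N|$ is nonnegative at every point. This requires a single
condition on $U$: a certain curve in Minkowski space must span a
spacelike cone. We verify it by an analysis of the radial ODE.

The scheme is that of the classical fields of extremals. The use of an
auxiliary equation adapted to the test function recalls the proof of
the isoperimetric inequality in \cite{cabre}. For harmonic $N$, our
Bochner inequality is the subharmonicity of $|\nabla N|^{1/2}$, due to Stein
and Weiss \cite{SW}, which also underlies the monotonicity formulas of
\cite{AM}. The work closest in spirit is the recent solution of the
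liquid drop problem by Chodosh and Gianocca \cite{CG}, where a Bochner
inequality for a capacitary potential controls the Coulomb repulsion.
Their argument also uses the isoperimetric inequality and the
Gauss-Bonnet theorem on connected level sets; ours uses neither.

Section 2 contains preliminary results, and Section 3 the study of $U$. In
Section 4 we prove Theorems \ref{teo1} and \ref{teo2} and Corollary
\ref{cor}. Section 5 is devoted to Theorem \ref{teo3}.

\section{Preliminaries}

We recall from \cite{ruiz10,IR} that $E$ is a reflexive Banach space,
that $C_0^\infty(\R^3)$ is dense in it, and that it embeds continuously
in $L^q(\R^3)$ for $q\in[3,6]$. If $u_n\rightharpoonup u$ in $E$, then
$\phi_{u_n}\rightharpoonup\phi_u$ in $D^{1,2}(\R^3)$. For $p\in[2,5)$, standard
elliptic estimates show that if $u\in E$ is a solution, then $u$ and
$\phi_u$ are $C^2$ and tend to zero at infinity. Nontrivial nonnegative
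solutions are positive and smooth.

Let $p=2$, and let $u$ solve \eqref{eqomega}, with $u\in H^1(\R^3)$ if
$\omega\neq0$. Combining the Pohozaev identity (see \cite{ruiz06,IR}) with
the equation tested against $u$, we get
\begin{equation}\label{poho}
3I_\mu(u)+\frac\omega2\intr u^2=0 .
\end{equation}
The last term is absent if $\omega=0$. Note also that
\begin{equation}\label{ampl}
\min_{t>0}\frac{J(tu)}{\int|tu|^3}
=\frac{\|\nabla u\|_{L^2}D(u)^{1/2}}{\sqrt2\int|u|^3}.
\end{equation}
From now on $I$ stands for $I_{\mu_1}$ with $p=2$. Since $J(u_\la)$ and
$\int|u_\la|^3$ both scale like $\la^3$, we have $I\ge0$ on $E_r$ and
$I(U)=0$. By \eqref{ampl}, to prove Theorem \ref{teo1} we must show that
$I\geq0$ on $E$ and find the zeros of $I$.

We will use two elementary tools. First, if $\chi_1,\chi_2\geq0$ are
Lipschitz and $\chi_1^2+\chi_2^2=1$, then
\begin{equation}\label{ims}
J(\chi_1u)+J(\chi_2u)=J(u)+\frac12\intr\big(|\nabla\chi_1|^2+|\nabla\chi_2|^2\big)u^2
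-\frac12\intr\phi_{\chi_1u}\,\chi_2^2u^2 .
\end{equation}
Second, $\D e^{-\delta\sqrt{|x|}}\le\frac{\delta^2}{4|x|}e^{-\delta\sqrt{|x|}}$,
so the maximum principle gives the following.

\begin{lemma}\label{comp}
Assume that $v\to0$ at infinity and that, for $|x|\ge R$,
$$|v|\le C_0,\qquad V\ge c_0/|x|,\qquad |-\D v+Vv|\le C_0e^{-\delta_0\sqrt{|x|}},$$
with $c_0,\delta_0>0$. Then $|v|\le Ce^{-\delta\sqrt{|x|}}$ for $|x|\geq R$, where $C,\delta>0$
depend only on $R,C_0,c_0,\delta_0$.
\end{lemma}

The next lemma applies to $U$. Its proof is a cutting argument
of the type used in \cite{LO,FKN}.

\begin{lemma}\label{decay}
Let $u\in E$ be a positive solution of \eqref{eq} with $p=2$, $\mu=\mu_1$.
Assume that $I(\chi u)\ge0$ for all bounded radial Lipschitz functions $\chi$.
Then $u+|\nabla u|\le Ce^{-\delta\sqrt{|x|}}$ for some $C,\delta>0$.
\end{lemma}

\begin{proof}
Set $\tau(R)=\int_{|x|>R}u^2/|x|\le4\pi\phi_u(0)$. Fix $\ell>0$. For
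$R\ge1$ take radial $\chi_1,\chi_2$ as in \eqref{ims}, with $\chi_1=1$
for $|x|\le R$, $\chi_2=1$ for $|x|\ge R+\ell$, and
$|\nabla\chi_1|^2+|\nabla\chi_2|^2\le\pi^2/(4\ell^2)$. We have
$\phi_{\chi_1u}\ge c/|x|$ for $|x|\geq1$, with $c>0$ independent of $R$
and $\ell$. Since $I(\chi_1u)+I(\chi_2u)\ge0=I(u)$, for $R$ large
\begin{align*}
c\,\tau(R+\ell)&\le\Big(\frac{\pi^2}{4\ell^2}+\mu_1\sup_{|x|\ge R}u\Big)
\int_{R<|x|<R+\ell}u^2\\
&\le\frac{3(R+\ell)}{\ell^2}\big(\tau(R)-\tau(R+\ell)\big).
\end{align*}
Iterating, $\tau(R)=O(R^{-c\ell/3})$. As $\ell$ is arbitrary and $|\D u|\le Cu$,
local estimates show that $u$ decays faster than any power. Hence
$\phi_u-\mu_1u\ge c/(2|x|)$ for large $|x|$. We conclude by Lemma
\ref{comp} and gradient estimates.
\end{proof}

\begin{lemma}\label{mubounds}
There holds $\frac{27}4\le\mu_1^2\le\frac{54}7$.
\end{lemma}

\begin{proof}
By \eqref{ampl}, $\frac29\mu_1^2$ is the minimum in $E_r$ of
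$\|\nabla u\|_{L^2}^2D(u)/\|u\|_{L^3}^6$. For $u=(1+|x|^2)^{-2}$ we have
$\int|\nabla u|^2=\frac{3\pi^2}8$, $D(u)=\frac{7\pi^2}{512}$ and
$\int u^3=\frac{7\pi^2}{128}$, so the quotient equals $\frac{12}7$.

For the lower bound take $u=tU$, $q(r)=\int_0^rs^2u^2ds$ and
$h=\sqrt{2q/r}$. Then $D(u)=4\pi\int_0^\infty r^2h^2u^2dr$, and
$(r^2h)'\ge\sqrt6\,r^2u$ by the arithmetic-geometric mean inequality.
Expanding $\int r^2(u'+hu)^2dr\ge0$ we get
$\int|\nabla u|^2+D(u)\ge\sqrt6\int u^3$. Optimizing in $t$, the
quotient at $U$ is at least $\frac32$.
\end{proof}

\section{The radial minimizer}

In this section and the next one, $p=2$ and $\mu=\mu_1$. As functions of $r=|x|$,
the profiles $U$ and $\Phi$ satisfy $\D U=(\Phi-\mu U)U$ and
\begin{equation}\label{newton}
-r^2\Phi'=\int_0^rs^2U^2ds,\qquad \Phi+r\Phi'=\int_r^\infty sU^2ds .
\end{equation}
By Lemma \ref{decay}, $U$ and its derivatives decay faster than any
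power, whereas $r\Phi$ has a positive limit. Our aim is Proposition
\ref{spacelike}.

\begin{lemma}\label{eta}
The function $\eta=\Phi/U$ satisfies $\eta'>0$ for $r>0$, and $\eta(0)<\mu$. In
particular $U'<0$.
\end{lemma}

\begin{proof}
Let $a_-<a_+$ be the roots of $a^2-\mu a+1=0$. Then $a_-a_+=1$, and
$a_+^2<5.6$ because $a_+^2+a_+^{-2}=\mu^2-2\le40/7$. The functions
$\psi_\pm=\Phi-a_\pm U$ (compare \cite{QS}) are positive for large $r$, and
\begin{equation}\label{psi}
-\D\psi_\pm=a_\pm U\psi_\pm,\qquad
\operatorname{div}(U^2\nabla\eta)=-U\psi_-\psi_+ .
\end{equation}
By the second equation, $\eta$ cannot have a minimum below $a_-$. So
$\psi_-\ge0$, and then $\psi_->0$. The functions $v_\pm=r\psi_\pm$ solve
$-v_\pm''=a_\pm Uv_\pm$. Hence $v_-$ is concave and increasing.

We claim that $v_+$ never passes from positive to negative values.
Otherwise, after replacing $U$ with some $U_\la$, there are $0\le r_0<1<R$
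such that $v_+$ vanishes at $r_0,1,R$, is positive in $(r_0,1)$ and is
negative in $(1,R)$. Set
$$V=a_+U,\qquad\kappa=V(1),\qquad\theta=\frac{v_-'(1)}{v_-(1)}\in(0,1],\qquad
\Theta=\int_1^RV\,dr .$$
Observe that $V=\kappa(v_--v_+)/(rv_-(1))$.

In $(r_0,1)$, concavity gives $V\le\kappa(\theta+(1-\theta)/r)$. The first
Dirichlet eigenvalues of $-d^2/dr^2$ in $(0,1)$ with weights $1$ and $1/r$
are $\pi^2$ and $j^2/4>3.6$, where $j=3.83\ldots$ is the first positive zero
of the Bessel function $J_1$. Testing the equation of $v_+$ with $v_+$ in
$(r_0,1)$, we get
\begin{equation}\label{b1}
\frac1\kappa\le\frac\theta{\pi^2}+\frac{1-\theta}{3.6}.
\end{equation}
Next, $v_-'(1)\ge\int_1^Ra_-Uv_-\ge a_-^2v_-(1)\Theta$, so that
\begin{equation}\label{b2}
\theta\ge\Theta/5.6 .
\end{equation}
In $(1,R)$ we have $V\ge\kappa/r\ge b^2$, where $b^2=\kappa/R$. Hence
$\Theta\ge\kappa\log R$. Moreover, the Pr\"ufer angle defined by $\tan\vartheta=bv_+/v_+'$
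increases by $\pi$ in $(1,R)$ and satisfies
$\vartheta'=b\cos^2\vartheta+(V/b)\sin^2\vartheta\le V/b$. Hence
$\Theta\ge\pi b$. It follows that
\begin{equation}\label{b3}
\Theta\ge\min\big\{\kappa\log\rho,\ \pi\sqrt{\kappa/\rho}\big\}\quad
\mbox{for every }\rho>1 .
\end{equation}
By \eqref{b1}, $\kappa\ge3.6$. We now apply \eqref{b3}, \eqref{b2} and \eqref{b1} in turn. The choice
$\rho=e$ gives $\Theta\ge3.6$, $\theta\ge0.64$ and $\kappa\ge6$. Then
$\rho=2.32$ gives $\Theta\ge5$, $\theta\ge0.89$ and $\kappa\ge8$. Finally,
$\rho=2.1$ gives $\Theta>5.6$ and $\theta>1$. This contradiction proves the claim.

The function $r^2U^2\eta'$ vanishes at $0$ and at infinity. By \eqref{psi}
and the claim, it first increases and then decreases. So it is positive,
and $\eta(0)<a_+<\mu$.
\end{proof}

We shall work with the scale invariant quantities
$$\a=-\frac{rU'}U,\quad\s=-\frac{r\Phi'}\Phi,\quad m=\mu r^2U,\quad
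f=r^2\Phi,\quad d=(1-\s)\eta^2 .$$
We have $\eta=\mu f/m$ and $0<\s<\min\{1,\a\}$. A dot will denote
$r\frac{d}{dr}$. Then
\begin{equation}\label{ode}
\dot\a=\a^2-\a+m-f,\quad\dot m=(2-\a)m,\quad\dot f=(2-\s)f,\quad
\dot\eta=(\a-\s)\eta .
\end{equation}
Formulas \eqref{newton} become
\begin{equation}\label{newton2}
\frac{\s\eta^2}f=\int_0^1t^2\frac{U(tr)^2}{U(r)^2}\,dt,\qquad
\frac df=\int_1^\infty t\,\frac{U(tr)^2}{U(r)^2}\,dt .
\end{equation}
The ratio $U'/\Phi'=\a/(\s\eta)$ is the mean value of $\mu-\eta$ in
$(0,r)$ with weight $s^2U^2$. Therefore it is decreasing, and
\begin{equation}\label{mean}
\mu-\eta\le\frac\a{\s\eta}\le\mu-\eta(0).
\end{equation}

\begin{lemma}\label{gauss}
There holds $d\ge f/(2\a)$.
\end{lemma}

\begin{proof}
The function $g=\a/r^2$ satisfies $rg'=r^2g^2-3g+\mu U-\Phi$.
Differentiating,
$$(r^4U^2g')'=r^4U^3g\Big(\frac{2g}U+\frac{\Phi'}{U'}-\mu\Big).$$
Suppose that $g'>0$ in a maximal interval $(r_1,r_2)$. The last factor is
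increasing there. Since $r^4U^2g'$ vanishes at $r_1$, that factor is
positive at points arbitrarily close to $r_1$, and hence in the whole interval. So
$r^4U^2g'$ is increasing in $(r_1,r_2)$. This is impossible, because it tends
to zero at $r_2$, also when $r_2=\infty$. Thus $g'\le0$, which gives
$U(tr)^2\ge U(r)^2e^{-\a(r)(t^2-1)}$ for $t\ge1$. We conclude by \eqref{newton2}.
\end{proof}

We now introduce some functions of Pohozaev type. Let
$$T=U'^2-\tfrac12\Phi'^2,\qquad P=\tfrac12\Phi U^2-\tfrac\mu3U^3,\qquad
H=\tfrac12T-P,$$
$$z=\tfrac23rH+\tfrac13\big(UU'-\tfrac12\Phi\Phi'\big),\qquad
w=2rz-\tfrac12r^2H,\qquad\Xi=2w+\tfrac12U^2-\tfrac14\Phi^2 .$$
The equations give $H'=-2T/r$ and
$\big(r^2(UU'-\frac12\Phi\Phi')\big)'=r^2(T+3P)$. From these we obtain
\begin{equation}\label{ids}
(r^2z)'=-r^2P,\qquad(r^2w)'=2r^2z,\qquad(rw)'=\tfrac12r^2H,\qquad\Xi'=-z .
\end{equation}
By \eqref{newton}, $r^2z$ and $\Xi$ tend to zero at infinity. By Lemma
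\ref{eta}, $P=\frac12U^3(\eta-\frac23\mu)$ changes sign at most once, from
negative to positive. Consequently
$$z>0,\qquad w>0,\qquad\Xi>0\qquad\mbox{for }r>0 .$$
Define
$$\zeta=-\frac z{UU'},\qquad X=\frac{2\Xi}{U^2}.$$
Since $\Xi'=-z$, the number $X(r)$ is a mean value of $\zeta$ in
$(r,\infty)$. The definitions of $z$, $w$ and $\Xi$ can be rewritten as
\begin{align}
6\zeta\a&=\s d+2\a^2-2\a-2f+\tfrac43m,\label{R1}\\
2X&=10\zeta\a-2\a+2-d=8w/U^2+2-\eta^2.\label{R2}
\end{align}

\begin{lemma}\label{alpha}
We have $\dot\a>0$ for $r>0$. As a consequence,
\begin{equation}\label{powers}
(3-2\a)\s\eta\le r^2U,\qquad(2\a-2)d\le f .
\end{equation}
\end{lemma}

\begin{proof}
Near the origin $\dot\a>0$, since $\eta(0)<\mu$. Suppose that $\dot\a$ has a first zero $r_1$.

If $\eta(r_1)\ge\mu$, then $f\ge m$ for $r\ge r_1$. Since $\a>\s$,
$$\ddot\a-(2\a-1)\dot\a=(2-\a)m-(2-\s)f<0\qquad\mbox{for }r\geq r_1 .$$
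So $\a$ decreases after $r_1$, which contradicts the decay of $U$.

Assume now that $\eta(r_1)<\mu$, and evaluate everything at $r_1$. By
\eqref{ode}, $\a<1$. Since $\a$ increases up to $r_1$, we have
$U(tr_1)\le t^{-\a}U(r_1)$ for $t\le1$. Then \eqref{newton2} and \eqref{mean} give
$$m\ge\mu(3-2\a)\s\eta\ge\a(3-2\a).$$
By \eqref{R1} and $\dot\a=0$, we have $0<6\zeta\a=\s d-\frac23m$. Therefore
$(1-\s)\eta>\frac23\mu(3-2\a)$, and so $\a>\frac34(1+\s)$. It follows that
$\frac34<\a<1$, $\s<\frac13$ and $m>1$. But then \eqref{R2} gives
$$2X=\big(\tfrac53\s-1\big)d-\tfrac{10}9m+2-2\a<0,$$
a contradiction.

Thus $\a$ is increasing, so $U(tr)\le t^{-\a(r)}U(r)$ for all $t>0$. Now
\eqref{powers} follows from \eqref{newton2}.
\end{proof}

\begin{lemma}\label{zeta}
There holds $\frac16\le\zeta\le\frac14$. Hence $\frac16\le X\le\frac14$
and $\eta(0)^2\ge\frac32$.
\end{lemma}

\begin{proof}
For a constant $c$, the function $Z_c=r^2(z+cUU')=r\a U^2(\zeta-c)$ vanishes
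at $0$ and at infinity, and
$$Z_c'=U^2h_c,\qquad h_c=c\a^2-\big(\tfrac12-c\big)f+\big(\tfrac13-c\big)m .$$

\medskip
{\bf Step 1.} Suppose that $\zeta<\frac16$ somewhere. At a negative minimum of
$Z_{1/6}$ we have $h_{1/6}=0$, $\dot h_{1/6}\ge0$ and $\zeta<\frac16$. By
\eqref{ode} and \eqref{R1}, these conditions read
$$m=2f-\a^2,\qquad2\s f\ge\a^2(4-\a),\qquad3\a>\s d+\tfrac23(f+\a^2).$$
Lemma \ref{gauss} gives $\s d\ge\a(4-\a)/4$, so that
\begin{equation}\label{low}
3\a>\tfrac14\a(4-\a)+\tfrac23(f+\a^2).
\end{equation}
As $f>\a^2/2$, this implies $\a<\frac83$.

On the other hand, \eqref{mean} and Lemma \ref{gauss} give
$\s\eta^2(m-f)\le\a f\le2\a^2(1-\s)\eta^2$. Since $m-f=f-\a^2$, this means
$\s(f+\a^2)\le2\a^2$. Hence $(4-\a)(f+\a^2)\le4f$, that is,
$f+\a^2\ge4\a$. Now \eqref{low} implies $\a>\frac83$, a contradiction.

\medskip
{\bf Step 2.} Suppose that $\zeta>\frac14$ somewhere. At a positive maximum
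of $Z_{1/4}$ we obtain in the same way
\begin{equation}\label{up}
f=\a^2+\tfrac13m,\qquad\a m+\s f\le4\a^2,\qquad\s d>\tfrac72\a-\tfrac23m .
\end{equation}
At that point $0<\dot\a=\frac23m-\a$. Thus $k=m/\a\in(\frac32,4)$. Set
$t=\eta/\mu=\frac13+\frac\a k$. By Lemma \ref{mubounds},
$\s d=\s(1-\s)\mu^2t^2\le\frac{27}{14}t^2$, and therefore
\begin{equation}\label{kt}
\tfrac{27}{14}t^2>k\big(\tfrac72-\tfrac23k\big)\big(t-\tfrac13\big).
\end{equation}
We distinguish three cases.

If $t\le\frac5{11}$, then \eqref{mean} gives
$\s d\le\s\eta^2\le\a t/(1-t)\le\frac56\a$. This contradicts \eqref{up},
since $k<4$.

If $\frac5{11}\le t\le\frac54$, then $\frac{10}3(t-\frac13)\ge\frac{27}{14}t^2$,
as one checks at the two endpoints. This contradicts \eqref{kt}, since
$k(\frac72-\frac23k)\ge\frac{10}3$.

If $t\ge\frac54$, then $\a=k(t-\frac13)>1$ and
$f=\a^2t/(t-\frac13)\le\frac{15}{11}\a^2$. By \eqref{up} and \eqref{powers},
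$$\frac{\s f}{2\a-2}\ge\s d>\frac56\a+\frac{2\s f}{3\a}\ge\frac{23}{18}\,\frac{\s f}\a .$$
Hence $\a<\frac{23}{14}$, which gives $k<2$ and $t<\frac32$. So
$k(\frac72-\frac23k)\ge\frac{15}4$. Since
$\frac{15}4(t-\frac13)\ge\frac{27}{14}t^2$ in $[\frac54,\frac32]$, we again
contradict \eqref{kt}.

\medskip
The bounds on $X$ follow by averaging. Finally, $\eta(0)^2=2-2X(0)$ by
\eqref{R2}, because $w(0)=0$.
\end{proof}

Let us endow $\R^3$ with the Minkowski product
$\langle x,y\rangle=x_1y_1+x_2y_2-x_3y_3$, and consider the curve
$$\Gamma(r)=\Big(\frac U{\sqrt2},\ \sqrt{2w},\ \frac\Phi2\Big).$$

\begin{proposition}\label{spacelike}
For every $r>0$, the Gram matrix of $\Gamma(r),\Gamma'(r)$ with respect to
$\langle\cdot,\cdot\rangle$ is positive definite.
\end{proposition}

\begin{proof}
We have $\langle\Gamma,\Gamma\rangle=\Xi>0$, so it suffices to show that the
Gram determinant is positive. We compute it in two ways.

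By \eqref{ids}, $\langle\Gamma,\Gamma'\rangle=-z/2$ and
$\langle\Gamma',\Gamma'\rangle=P+2z^2/w$. So the determinant has the sign of
$$G_1=\frac12r^2U\Big(\eta-\frac23\mu\Big)+\zeta^2\a^2\Big(\frac{2U^2}w-\frac1{2X}\Big).$$
The sign does not change if we replace $\Gamma$ with
$\sqrt2\,\Gamma/U=(1,\sqrt{s-1+X},\sqrt s)$, where $s=\eta^2/2$. For this curve the
determinant is $\frac{s'^2}{4s(s-1+X)}\,G_2$, with
$$G_2=X(1-X)+2X\tau-\Big(1-\frac2{\eta^2}\Big)\tau^2,\qquad
\tau=\frac{sX'}{s'}=\beta(X-\zeta),\qquad\beta=\frac\a{\a-\s}.$$
By Lemma \ref{zeta}, $X(1-X)\ge\frac5{36}$, $2X(X-\zeta)\ge-\frac1{36}$ and
$|X-\zeta|\le\frac1{12}$. Hence
\begin{equation}\label{G2}
G_2\ge\frac{5-\beta}{36}-\Big(1-\frac2{\eta^2}\Big)^+\frac{\beta^2}{144}.
\end{equation}

\medskip
{\bf Case 1:} $\eta\le\frac23\mu$. Since $\eta\ge\eta(0)>\mu/3$, \eqref{mean} gives
$\s/\a\le9/(2\mu^2)\le\frac23$. So $\beta\le3$. Also $\eta^2\le\frac{24}7$, so
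$1-2/\eta^2\le\frac5{12}$. Then $G_2>0$ by \eqref{G2}.

\medskip
{\bf Case 2:} $\a\ge\frac85$. Here $\beta\le\a/(\a-1)\le\frac83$, and
\eqref{G2} gives $G_2\ge\frac7{108}-\frac4{81}>0$.

\medskip
{\bf Case 3:} $\eta>\frac23\mu$ and $\a<\frac85$. Since
$\mu-\eta(0)<\frac85$, by \eqref{mean} and \eqref{powers} we have
$r^2U\ge\frac58\a(3-2\a)$ as long as $\a\le\frac34$. Afterwards, while
$\a<2$, the function $r^2U$ increases and so stays above $\frac{45}{64}$. In both cases
$r^2U\ge\a^2/4$. By \eqref{R2}, $2U^2/w\ge16/\eta^2$. Therefore
$$\frac{G_1}{\a^2}\ge\frac18\Big(\eta-\frac23\mu\Big)
-\frac1{16}\Big(3-\frac{16}{\eta^2}\Big)^+ .$$
This is positive, because $\eta>\frac23\mu$ and
$$\frac\eta8+\frac1{\eta^2}\ge3\cdot16^{-2/3}>0.47>\frac\mu{12}+\frac3{16}.\qedhere$$
\end{proof}

\section{The case $p=2$; proof of Theorems \ref{teo1} and \ref{teo2}}

Let us set
$$U_\la=\la^2U(\la r),\quad\Phi_\la=\la^2\Phi(\la r),\quad
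w_\la=\la^4w(\la r),\quad z_\la=\la^5z(\la r).$$
By Proposition \ref{spacelike}, the plane spanned by $\Gamma$ and $\Gamma'$ does not
contain $(0,0,1)$. Thus the vectors $(U',w')$ and $(2U,4w)$ are independent, and
$\sqrt w/U$ has nonzero derivative. This ratio goes from $0$ to $+\infty$,
since $w(0)=0$ and $8w/\Phi^2\to1$ at infinity. Hence
$$(\la,r)\longmapsto(u,F)=(U_\la(r),w_\la(r))$$
is a diffeomorphism of $(0,\infty)^2$ onto itself. We denote its inverse by
$(\Lambda,R)$, and define the functions $\Psi$ and $\mathcal S$ of $(u,F)$ by
$$\Psi(U_\la(r),w_\la(r))=\Phi_\la(r),\qquad
\mathcal S(U_\la(r),w_\la(r))=2z_\la(r).$$
For each $(u,F)\in(0,\infty)^2$ we introduce the quadratic form
$$Q(x_1,x_2)=\frac{x_1^2}2+\frac{x_2^2}{2F}-\frac14(\Psi_ux_1+\Psi_Fx_2)^2 .$$

\begin{lemma}\label{field}
The form $Q$ is positive definite. If $(u,F)=(U_\la(r),w_\la(r))$, then for all
$x_1,x_2\in\R$,
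\begin{multline}\label{square}
\frac{x_1^2}2-\frac14(\Psi_ux_1+\Psi_Fx_2)^2+\frac12\Psi u^2-\frac\mu3u^3
+\frac{(x_2-\mathcal S)^2}{2F}+\mathcal S_ux_1+\mathcal S_Fx_2\\
=Q\big(x_1-U_\la'(r),\,x_2-w_\la'(r)\big).
\end{multline}
Moreover, $\Psi$ and $\mathcal S$ extend continuously to $[0,\infty)^2$, with
\begin{equation}\label{bdry}
\Psi(0,F)=\sqrt{8F},\qquad\Psi(u,0)=\eta(0)u,\qquad
0\le\mathcal S\le Cu(u+\sqrt F)^{3/2}.
\end{equation}
The function $\Psi$ is Lipschitz in the variables $(u,\sqrt F)$, and $\mathcal S$ is locally
Lipschitz in $[0,\infty)\times(0,\infty)$.
\end{lemma}

\begin{proof}
For the first two assertions we can assume $\la=1$. By construction, the derivatives of
$(\Psi,\mathcal S)$ in the directions $(U',w')$ and $(2U,4w)$ are $(\Phi',2z')$ and
$(2\Phi,10z)$, respectively. The form $Q$ is the pull-back of the Minkowski product by the map
$(u/\sqrt2,\sqrt{2F},\Psi/2)$, whose differential sends these two directions to
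$\Gamma'$ and $2\Gamma$. So $Q$ is positive definite by Proposition
\ref{spacelike}.

Let $q$ be the left hand side of \eqref{square}, a polynomial with quadratic
part $Q$. We must check that $q$ and its gradient vanish at $(U',w')$. By
\eqref{ids},
$$w'-2z=-\frac{2w}r,\qquad2z'=\D w-\frac{2w}{r^2},\qquad\D w=-\frac12T-P .$$
So $q(U',w')=\frac12T+P+2w/r^2+2z'=0$. At that point, the derivative of $q$ in the
direction $(U',w')$ is
$$T-\frac{2w'}r+2z'=\frac12T-P-\frac{2(rw)'}{r^2}=0,$$
and its derivative in the direction $(2U,4w)$ is
$$2UU'-\Phi\Phi'+4(w'-2z)+10z=2\Xi'+2z=0 .$$
This proves \eqref{square}.

The positivity of $Q$ gives $|\Psi_u|\le\sqrt2$ and $|\Psi_F|\le\sqrt{2/F}$.
So $\Psi$ is Lipschitz in $(u,\sqrt F)$, and its boundary values are found by letting
$r\to\infty$ and $r\to0$. The behavior of the profiles at $0$ and at infinity
gives the scale invariant bounds
$$|U_\la'|+|\Phi_\la'|\le C\Phi_\la^{3/2},\qquad w_\la\le Cr^2\Phi_\la^3 .$$
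Since $2z\le\frac12U|U'|$ and $z(0)=0$, we obtain the bound on
$\mathcal S$ and its continuity. Finally, the vanishing of the gradient of $q$ means that
$$\mathcal S_u=\tfrac12\Phi_\la'\Psi_u-U_\la',\qquad
\mathcal S_F=\tfrac12\Phi_\la'\Psi_F+\tfrac2r .$$
Both are bounded when $u$, $F$ and $1/F$ are bounded.
\end{proof}

For $M>0$, let $\mathcal D_M$ be the set of Lipschitz functions $u\ge0$ such that
$u+|\nabla u|\le M(1+|x|)^{-4}$ a.e.

\begin{lemma}\label{aux}
Let $u\in\mathcal D_M$ and $\e\in(0,1)$. There exists $N\in W^{3,q}_{loc}(\R^3)$,
for all $q<\infty$, such that
$$-\D N=\mathcal S(u,F),\qquad F=|\nabla N|+\e .$$
Moreover $|\nabla N|\le C(1+|x|)^{-2}$ and $\|\nabla N\|_{C^{0,1/2}}\le C$, where
$C$ depends only on $M$.
\end{lemma}

\begin{proof}
Given a continuous function $F$ with $\e\le F\le M_1$, set
$N=\mathcal S(u,F)\star\frac1{4\pi|x|}$. By \eqref{bdry}, the source is bounded by
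$C(1+M_1^{3/4})(1+|x|)^{-4}$. So both estimates for $\nabla N$ hold with a
constant $C(1+M_1^{3/4})$. If $M_1$ is large in terms of $M$, then
$F\mapsto|\nabla N|+\e$ maps this convex set of functions into itself. The map is continuous
and compact in the uniform norm, so it has a fixed point by Schauder's theorem.
For the fixed point, $F\in W^{1,q}_{loc}$. Then $\mathcal S(u,F)\in W^{1,q}_{loc}$ by Lemma
\ref{field}, and hence $N\in W^{3,q}_{loc}$.
\end{proof}

With $u,N,F$ as in Lemma \ref{aux}, we write $S=\mathcal S(u,F)$ and $\psi=\Psi(u,F)$.
Where $\nabla N\ne0$ we set
$$n=-\frac{\nabla N}{|\nabla N|},\qquad\Pi=\mathrm{Id}-n\otimes n,\qquad Y=-\nabla^2N .$$
Then $Yn=\nabla F$ and $\operatorname{tr}Y=S$. The trace-free part of $Y$ on $n^\perp$ is
$$Y_0=\Pi Y\Pi-\tfrac12(S-n\cdot\nabla F)\Pi .$$
On the set $\{u>0,\ \nabla N\ne0\}$ we define
$$\mathcal R=\sum_{i=1}^3Q\big(\partial_iu-U_\Lambda'(R)\,n_i,\
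\partial_iF-w_\Lambda'(R)\,n_i\big)+\frac{|Y_0|^2}F,$$
where $Q,\Lambda,R$ are evaluated at $(u(x),F(x))$. Elsewhere we set $\mathcal R=0$. Thus
$\mathcal R\ge0$. The following estimate is the core of the paper.

\begin{proposition}\label{main}
With the above notation,
$$I(u)+\sqrt{2\e}\intr u^2\ \ge\ \frac14\intr|\nabla(\psi-\phi_u)|^2+\intr\mathcal R .$$
\end{proposition}

\begin{proof}
{\bf Step 1.} For $t>0$ let $F_t=(|\nabla N|^2+t^2)^{1/2}$. Then
$$\D F_t=\frac{|Y|^2-|\nabla F_t|^2}{F_t}-\frac{\nabla N\cdot\nabla S}{F_t},$$
and the first term is nonnegative. Where $\nabla N\ne0$ we have
\begin{align*}
|Y|^2-|\nabla F|^2&=|\Pi\nabla F|^2+\tfrac12(S-n\cdot\nabla F)^2+|Y_0|^2\\
&\ge\tfrac12|\nabla F-Sn|^2+|Y_0|^2 .
\end{align*}
Let $t\to0$, and use Fatou's lemma and $|\nabla N|\le F$. In the sense of distributions,
\begin{equation}\label{bochner}
\D F\ge\Big(\frac{|\nabla F-Sn|^2}{2F}+\frac{|Y_0|^2}F+n\cdot\nabla S\Big)
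\mathbf 1_{\{\nabla N\ne0\}} .
\end{equation}

\medskip
{\bf Step 2.} Define
$$\mathcal L=\frac12|\nabla u|^2-\frac14|\nabla\psi|^2+\frac12\psi u^2-\frac\mu3u^3 .$$
We claim that the sum of $\mathcal L$ and the right hand side of \eqref{bochner} equals
$\mathcal R$ almost everywhere.

On $\{u>0,\ \nabla N\ne0\}$, decompose $\nabla u$ and $\nabla F$ in an orthonormal frame containing $n$.
For the components along $n$ we use \eqref{square}. The other two components contribute exactly
their value under $Q$.

Almost everywhere on $\{u=0,\ \nabla N\neq0\}$ we have $\nabla u=0$, $S=0$, $\nabla S=0$
and $\nabla\psi=\nabla\sqrt{8F}$. So $\mathcal L=-|\nabla F|^2/(2F)$ there, and the sum is
$|Y_0|^2/F$. We add this nonnegative term to $\mathcal R$ for the purpose of this proof.

Almost everywhere on $\{\nabla N=0\}$ we have $Y=0$. Hence $S=0$, which forces $u=0$, and then
$\mathcal L=0$.

This proves the claim. In particular, $\mathcal L+\D F\ge\mathcal R$ in the sense of distributions.

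\medskip
{\bf Step 3.} We test this inequality with $\chi(x/\rho)$, where $\chi$ is a standard cut-off
function. Since $F-\e=O(|x|^{-2})$, the contribution of $\D F$ is $O(1/\rho)$. Letting
$\rho\to\infty$, we obtain $\nabla\psi\in L^2$ and $\int\mathcal L\ge\int\mathcal R$.

The function $\tilde\psi=\psi-\sqrt{8\e}$ is $O(|x|^{-1})$, so it belongs to
$D^{1,2}(\R^3)$ and $\int\tilde\psi u^2=\int\nabla\tilde\psi\cdot\nabla\phi_u$. Therefore
$$\intr\mathcal L=I(u)-\frac14\intr|\nabla(\psi-\phi_u)|^2+\sqrt{2\e}\intr u^2 .\qedhere$$
\end{proof}

The next lemma treats equality and near equality at the same time.

\begin{lemma}\label{rigid}
Let $u_k,u\in\mathcal D_M$, with $u\not\equiv0$ and $u_k\to u$ uniformly. Assume that
$I(u_k)\le\delta_k^2$, where $0<\delta_k\to0$. Then $u=U_\la(\cdot-x_0)$ for some $\la>0$ and
$x_0\in\R^3$, provided that $u>0$ in $\R^3$. In that case, for every closed annulus $\Omega\subset\R^3\setminus\{x_0\}$ centered at $x_0$ there are, along a
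subsequence, $\la_k\to\la$ and $x_k\to x_0$ such that
\begin{equation}\label{close}
\|u_k-U_{\la_k}(\cdot-x_k)\|_{L^2(\Omega)}=O(\delta_k).
\end{equation}
\end{lemma}

\begin{proof}
Let $u>0$. We apply Lemma \ref{aux} and Proposition \ref{main} to $u_k$, with $\e_k=\delta_k^4$. Then
$$\intr|\nabla(\psi_k-\phi_{u_k})|^2+\intr\mathcal R_k=O(\delta_k^2).$$
Up to a subsequence, $\nabla N_k$ converges uniformly. So $F_k\to F$ uniformly for some continuous $F\geq0$,
and $\Psi(u,F)=\phi_u$. Since $\phi_u/u\to\infty$ at infinity, \eqref{bdry} shows that
$F\not\equiv0$.

Let $\mathcal O$ be a connected component of $\{F>0\}$, and let $\Omega\subset\mathcal O$ be a
closed ball or annulus. On $\Omega$, for $k$ large, $(u_k,F_k)$ stays in a compact subset of
$(0,\infty)^2$. There $Q$ is uniformly positive definite and $\Lambda,R$ are smooth. Set
$\Lambda_k=\Lambda(u_k,F_k)$ and $R_k=R(u_k,F_k)$. In the direction $(U_\la',w_\la')$, the derivative of
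$\Lambda$ is $0$ and that of $R$ is $1$. Hence the quantities
$$\nabla\Lambda_k,\qquad\nabla R_k-n_k,\qquad\nabla F_k-w_{\Lambda_k}'(R_k)\,n_k,\qquad Y_{0,k}$$
are $O(\delta_k)$ in $L^2(\Omega)$. By \eqref{ids}, $S_k-w_{\Lambda_k}'(R_k)=2F_k/R_k$. It follows that
$$\nabla n_k=\frac{\Pi_kY_k}{F_k-\e_k}=\frac{\Pi_k}{R_k}+O(\delta_k),\qquad
\nabla(R_kn_k)=\mathrm{Id}+O(\delta_k)\qquad\mbox{in }L^2(\Omega).$$
By the Poincar\'e inequality, there are constants $\la_k$ and $x_k$ such that
$$\Lambda_k=\la_k+O(\delta_k),\qquad R_kn_k=x-x_k+O(\delta_k)\qquad\mbox{in }L^2(\Omega).$$
Since $u_k=U_{\Lambda_k}(R_k)$, this gives \eqref{close}.

The functions $\Lambda_k$ and $R_kn_k$ converge locally uniformly in $\mathcal O$. By the above, the
limits of $\Lambda_k$ and $x-R_kn_k$ are locally constant. So they are equal to constants $\la$ and $x_0$, and
$$u=U_\la(|x-x_0|),\qquad F=w_\la(|x-x_0|)\qquad\mbox{in }\mathcal O .$$
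Since $F=0$ on $\partial\mathcal O$, we must have $\partial\mathcal O\subset\{x_0\}$. Therefore
$\mathcal O=\R^3\setminus\{x_0\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo1}]
If $u\in C_0^\infty(\R^3)$, then $|u|\in\mathcal D_M$ for some $M$. Letting $\e\to0$ in
Proposition \ref{main}, we get $I(u)=I(|u|)\ge0$. By density, $I\ge0$ on $E$. In view of
\eqref{ampl}, this is \eqref{lions} with $K=3/(\sqrt2\mu_1)$, and equality holds for the functions
in the statement.

Conversely, let $u\ne0$ give equality. After multiplying $u$ by a constant, $I(u)=0$. Then
$|u|$ minimizes $I$ on $E$, so it is a positive solution and $u$ has constant sign. By Lemma
\ref{decay}, $|u|\in\mathcal D_M$ for some $M$. Lemma \ref{rigid}, with $u_k=|u|$, gives
$|u|=U_\la(\cdot-x_0)$. The remaining assertions are contained in Lemmas \ref{mubounds} and \ref{eta}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo2}]
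The four functions belong to the kernel, by the invariances of the equation. Let
$v\in H^1(\R^3)$ solve $Lv=0$. By elliptic regularity and Lemma \ref{comp}, $v$ and $\nabla v$
decay faster than any power. So $|U+tv|\in\mathcal D_M$ for $|t|\le1$ and some $M$. Since $I(U)=0$,
$I'(U)=0$ and $Lv=0$, we have
$$I(|U+tv|)=I(U+tv)=O(|t|^3).$$
Let $\Omega$ be a closed annulus centered at the origin. By Lemma \ref{rigid} there are
$t_k\to0^+$ and $(\la_k,x_k)\to(1,0)$ such that
$$U+t_kv=U_{\la_k}(\cdot-x_k)+O(t_k^{3/2})\qquad\mbox{in }L^2(\Omega).$$
The four functions are linearly independent on $\Omega$; recall that $\a$ is strictly increasing.
Hence $|\la_k-1|+|x_k|=O(t_k)$. Dividing by $t_k$ and passing to the limit, we find that $v$ is a linear combination of them on $\Omega$.
Since $\Omega$ is arbitrary, the proof is complete.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Here $\mu$ is again arbitrary. By Theorem \ref{teo1}, $I_\mu(u)\ge\frac13(\mu_1-\mu)\int|u|^3$ on $E$. Together with
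\eqref{poho} and the description of the zeros of $I$, this proves (1) and the nonexistence part of (2).

Let $\mu>\mu_1$, and let $e(t)$ be the infimum of $I_\mu$ over radial $u\in H^1(\R^3)$ with
$\int u^2=t$. It is finite by the Gagliardo-Nirenberg inequality. By scaling $e(t)=t^3e(1)$, and
$e(1)<0$ because $I_\mu(U)<0$. A nonnegative minimizing sequence for $e(1)$ is bounded in $H^1$, and so
relatively compact in $L^3$. Its weak limit $u$ has mass $t\le1$, and $t^3e(1)\le I_\mu(u)\le e(1)$.
So $t=1$, and $u$ is a positive solution of \eqref{eqomega} for some $\omega$. By \eqref{poho},
$\omega=-6e(1)>0$. The functions $u_\la$ then give solutions for every $\omega>0$.
\end{proof}

\section{Ground states in the case $p>2$}

Let $p\in(2,5)$ and $\gamma=3/(2p-1)<1$, and set
$$\mathcal C_p(u)=\intr|u|^{p+1},\qquad
s_p=\inf_{u\in E\setminus\{0\}}\frac{J(u)}{\mathcal C_p(u)^\gamma}.$$
By \cite[Section 3]{IR}, ground states exist and their energy is the mountain-pass level of $I_\mu$. Moreover, every nontrivial solution satisfies $I_\mu(u)=\max_{\la>0}I_\mu(u_\la)$. The
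mountain-pass level is at most $\max_{\la>0}I_\mu(v_\la)$ for every $v\ne0$, and this maximum is an increasing function of
$J(v)/\mathcal C_p(v)^\gamma$. Hence every ground state $u$ achieves $s_p$. So does $|u|$, and therefore
$u$ has constant sign.

We say that a positive minimizer $u$ for $s_p$ is \emph{normalized} if $u(0)=\max u=1$. It solves
\eqref{eq} with $\mu$ replaced by a multiplier $\nu$. Differentiating along $u_\la$, we find
\begin{equation}\label{nu}
\nu=\gamma(p+1)\,s_p\,\mathcal C_p(u)^{\gamma-1}.
\end{equation}
Every ground state is obtained from a normalized minimizer by a change of sign, a translation and the
scaling with $\la^{4-2p}\nu=\mu$.

\begin{lemma}\label{compact}
Let $p_n\to2^+$, and let $u_n$ be normalized minimizers for $s_{p_n}$, with multipliers $\nu_n$. Then $\nu_n\to\mu_1$ and
$u_n\to U$ uniformly. Moreover, $u_n\le Ce^{-\delta\sqrt{|x|}}$ for large $n$, with $C,\delta>0$ independent
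of $n$.
\end{lemma}

\begin{proof}
{\bf Step 1.} Write $\mathcal C_n=\mathcal C_{p_n}(u_n)$ and $\gamma_n=3/(2p_n-1)$. By Theorem \ref{teo1} and $u_n\le1$, we have
$J(u_n)\ge\frac{\mu_1}3\mathcal C_n$. Using $U$ as a test function for $s_{p_n}$, we get
\begin{equation}\label{sp}
\frac{\mu_1}3\,\mathcal C_n^{1-\gamma_n}\le s_{p_n}\le\frac{\mu_1}3\big(1+C(p_n-2)\big).
\end{equation}
Since $1-\gamma_n$ is of order $p_n-2$, the sequence $\mathcal C_n$ is bounded, and so $u_n$ is bounded in $E$.

From $-\D u_n\le\nu_nu_n$ and $u_n(0)=1$, the local maximum principle gives
$\mathcal C_n\ge c\,\nu_n^{-3/2}$. Then $\nu_n\le C\nu_n^{3(1-\gamma_n)/2}$ by \eqref{nu}. Hence $\nu_n$ is
bounded, and $\mathcal C_n$ is bounded away from zero. Now \eqref{nu} and \eqref{sp} give $\nu_n\to\mu_1$.

The potentials $\phi_{u_n}$ are bounded in $L^6$ and $|\D\phi_{u_n}|\le1$, so they are uniformly bounded.
Thus $\nabla u_n$ is uniformly bounded too. Any subsequence has a further subsequence that converges, weakly in $E$ and in
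$C^1_{loc}$, to a solution with $p=2$ and $\mu=\mu_1$ whose maximum is $1$ and is attained at the origin. By
Corollary \ref{cor}, the limit is $U$.

\medskip
{\bf Step 2.} There is $c_0>0$ such that the potential of $u_n^2\mathbf 1_{\{|x|<1\}}$ is at least $2c_0/|x|$
for $|x|\ge1$. Fix $R_0>1$ such that $\mu_1U<c_0/(2|x|)$ for $|x|\ge R_0$. We claim that, for large $n$,
\begin{equation}\label{claim}
\nu_nu_n<c_0/|x|\qquad\mbox{for }|x|\ge R_0 .
\end{equation}
Otherwise, along a subsequence, let $y_n$ be a point of least modulus $R_n\ge R_0$ at which this inequality fails. By Step 1,
$R_n\to\infty$. In the region $R_0<|x|<R_n$ we have $\D u_n\ge(c_0/R_n)u_n$. Comparison in balls of radius $R_n/4$ then gives
$$u_n\le Ce^{-c\sqrt{R_n}}\qquad\mbox{for }R_n/3\le|x|\le2R_n/3 .$$
Choose $\chi_1,\chi_2$ as in \eqref{ims}, with $\chi_1=1$ for $|x|\le R_n/3$, $\chi_2=1$ for
$|x|\ge2R_n/3$, and bounded gradients. Since $\nabla u_n$ is bounded, $u_n\ge c/R_n$ in a ball of radius
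$c/R_n$ around $y_n$. So \eqref{ims} yields
$$J(\chi_1u_n)+J(\chi_2u_n)\le J(u_n)-cR_n^{-6}$$
for large $n$. On the other hand, $t\mapsto t^{\gamma_n}$ is subadditive, so
$$J(\chi_1u_n)+J(\chi_2u_n)\ge s_{p_n}\big(\mathcal C_n-o(R_n^{-6})\big)^{\gamma_n}
=J(u_n)-o(R_n^{-6}).$$
This contradiction proves \eqref{claim}. Hence $\phi_{u_n}-\nu_nu_n^{p_n-1}\ge c_0/|x|$ for $|x|\ge R_0$.
Lemma \ref{comp} gives the uniform decay, and the uniform convergence follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo3}]
It suffices to prove that the normalized minimizer is unique for $p$ close to $2$. Indeed, it is then
invariant under all rotations about the origin.

Suppose that for some $p_n\to2^+$ there are two different normalized minimizers $u_n$ and $\tilde u_n$, with
multipliers $\nu_n$ and $\tilde\nu_n$. Define
$$t_n=\|u_n-\tilde u_n\|_{L^\infty}+|\nu_n-\tilde\nu_n|,\qquad
v_n=\frac{u_n-\tilde u_n}{t_n},\qquad\theta_n=\frac{\nu_n-\tilde\nu_n}{t_n}.$$
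Subtracting the two equations, we get
$$-\D v_n+(\phi_{u_n}-\nu_nb_n)v_n=\theta_n\tilde u_n^{p_n}
-\tilde u_n\Big(\big((u_n+\tilde u_n)v_n\big)\star\frac1{4\pi|x|}\Big),$$
where $b_n=p_n\int_0^1(su_n+(1-s)\tilde u_n)^{p_n-1}ds\to2U$. By Lemmas \ref{compact} and \ref{comp},
$|v_n|\le Ce^{-\delta\sqrt{|x|}}$ uniformly in $n$. So, up to a subsequence, $\theta_n\to\theta$ and $v_n\to v$
uniformly and in $C^1_{loc}$. Here $v\in H^1(\R^3)$ and
$$Lv=\theta U^2,\qquad v(0)=0,\qquad\nabla v(0)=0,\qquad\|v\|_{L^\infty}+|\theta|=1 .$$
Testing with $2U+x\cdot\nabla U$ gives $\theta\int U^3=0$. Thus $\theta=0$, and by Theorem \ref{teo2},
$$v=a(2U+x\cdot\nabla U)+\xi\cdot\nabla U$$
for some $a\in\R$ and $\xi\in\R^3$. The condition $v(0)=0$ gives $a=0$. Since
$\nabla^2U(0)=\frac13(\eta(0)-\mu_1)\mathrm{Id}$ is invertible, the condition $\nabla v(0)=0$ gives $\xi=0$.
So $v=0$, a contradiction.
\end{proof}

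\end{document}
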